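# Non-integrable quantum Ising chains driven through the critical point: Grassmann representation and Kibble–Zurek scaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the transverse-field Ising ring with a weak, finite-range, generically non-integrable perturbation, and sweep the field across its critical value at rate $1/\tau$. We prove the finite-size Kibble–Zurek scaling conjecture for the distribution of the energy. When the length $L$ and the time $\tau$ diverge with $L^2/\tau$ fixed, this distribution converges to that of a family of independent Landau–Zener systems. The perturbation is held fixed, and it enters the limit only through the critical field and two changes of units. We obtain the probability of ending the sweep in the ground state, and the $\tau^{-1/2}$ law for the density of defects with its prefactor. The proof combines a multiscale analysis in imaginary time with a construction of approximate solutions of the Schrödinger equation out of imaginary-time evolutions.

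## 1 Introduction

This article concerns the real-time evolution of a quantum Ising chain whose transverse field is lowered slowly through its critical value. The gap closes there, so the evolution cannot remain adiabatic. The argument of Kibble and Zurek [Ki76, Zu85], adapted to quantum transitions in [ZDZ05, Po05, Dz05], predicts that a sweep of duration $\tau$ leaves one excitation per length of order $\tau^{1/2}$. Its modern form [CEGS12, KCH12] is a universality conjecture: if time and the size of the system are measured in units of $\tau^{1/2}$, the dynamics has a limit, which is the same for all chains in the Ising class. For the nearest-neighbor chain the limit can be computed [Dz05, KCH12]. We prove that the energy distribution keeps this limit under weak perturbations which destroy the exact solution.

The setting is the following. For even $L$, let $X_x,Y_x,Z_x$ be Pauli matrices on the ring $\mathbb Z_L$, and let
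$$H(h)=-\sum_x Z_xZ_{x+1}-h\sum_x X_x+\lambda\sum_x V_x. \tag{1.1}$$
Here $V_x$ is the translate of a fixed Hermitian operator $V_0$ acting on finitely many sites. We assume that $V_0$ is real in the $Z$ basis, is invariant under $x\mapsto-x$, and commutes with $P=\prod_xX_x$. Examples are $Z_{-1}Z_1$, $X_{-1}X_0+X_0X_1$, and their linear combinations. The coupling $\lambda$ may have either sign. We work in the conserved sector $P=1$, and write $E(h)$ for the lowest eigenvalue in that sector.

Given a critical field $h_c$ and fields $h_f<h_c<h_i$, let $\Psi(t)$ solve
$$i\partial_t\Psi=H(h(t))\Psi,\qquad h(t)=h_c-t/\tau, \tag{1.2}$$
starting from the ground state at the time when $h(t)=h_i$, and stopping when $h(t)=h_f$.

The limit is described by two-level systems. With $\sigma^1,\sigma^2,\sigma^3$ the $2\times2$ Pauli matrices, put
$$\mathcal K=\{\pi,3\pi,5\pi,\dots\},\qquad \mathfrak h_k(\mu)=\mu\sigma^3+k\sigma^1,\qquad \omega_k(\mu)=\sqrt{k^2+\mu^2}.$$
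For $\alpha>0$, consider the solution of $i\partial_s\psi=\mathfrak h_k(-\alpha s)\psi$ that is in the lower level at $s=-\infty$. Let $p_k(s)$ be its probability of being in the upper level at time $s$. The Landau–Zener formula [Ze32] states that $p_k(+\infty)=e^{-\pi k^2/\alpha}$.

**Theorem 1.1.** *Fix $V_0$ as above and $h_{\max}>1$. There are $\lambda_0>0$ and real-analytic functions $h_c(\lambda),v(\lambda),\zeta(\lambda)$ on $|\lambda|\le\lambda_0$, equal to $1,2,1$ at $\lambda=0$, with the following property. Fix $|\lambda|\le\lambda_0$ and $0\le h_f<h_c<h_i\le h_{\max}$, and let $L,\tau\to\infty$ with*
$$\frac{\zeta L^2}{v\tau}\longrightarrow\alpha\in(0,\infty).$$
*Then the ground state is unique along the whole sweep for large $L$, and:*

1. *For every $s\in\mathbb R$, at time $t=sL/v$, the distribution of $\frac Lv\big(H(h(t))-E(h(t))\big)$ in the state $\Psi(t)$ converges weakly to that of*
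$$\sum_{k\in\mathcal K}2\,\omega_k(\alpha s)\,B_k, \tag{1.3}$$
*where the $B_k\in\{0,1\}$ are independent, with means $p_k(s)$.*

2. *The probability of being in the ground state at the end of the sweep converges to*
$$\prod_{k\in\mathcal K}\big(1-e^{-\pi k^2/\alpha}\big). \tag{1.4}$$

After the transition, the excitations are kinks of rest energy $v\zeta|h-h_c|$. Accordingly, we measure their number by $\mathcal N=(H-E)/(v\zeta|h-h_c|)$.

**Corollary 1.2.** *In the limit of Theorem 1.1, followed by $s\to+\infty$, the distribution of $\mathcal N$ converges to that of $2\sum_kB_k$, with independent $B_k$ of means $e^{-\pi k^2/\alpha}$. If next $\alpha\to\infty$, then $2\pi\mathcal N/\sqrt\alpha\to1$ in probability. In this iterated limit,*
$$\frac{\mathcal N}{L}\sim\frac1{2\pi}\sqrt{\frac{\zeta}{v\tau}} .$$

At $\lambda=0$ these are the defect density of Dziarmaga [Dz05] and the kink statistics of del Campo [dC18]. Kolodrubetz, Clark and Huse [KCH12] computed the finite-size scaling functions of the nearest-neighbor chain and tested their universality numerically. We know of no earlier proof for a non-integrable chain.

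The adiabatic theorems for extended systems [BDF18, MT19] need a gap. The Wick rotation method of [GLMP24] treats weak driving at positive temperature, whereas here the driving is as large as the level spacing and produces excitations with probability of order one. The crossing studied in [BFG17] is that of a quadratic Hamiltonian. Universality for weakly perturbed classical Ising models is known for energy correlations [PS, GGM12, AGG22, AGG23], and has recently been announced for spin correlations [OAI26], but these are equilibrium statements.

The theorem has three restrictions, besides the smallness of $\lambda$. The ratio $L^2/\tau$ is arbitrary but finite, so we do not treat the limit $L\to\infty$ at fixed $\tau$. Convergence is in distribution, and we make no claim about moments. At the final field $h_f$ we control only the ground state probability; the kinks are counted as the system leaves the critical region.

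The idea that we take from Antinucci, Giuliani and Greenblatt [AGG22] is to tune finitely many counterterms so that the interacting model differs from a dressed free one by terms which decay along the renormalization group flow, and to perform the localization in position space. They use this to handle a boundary. We use it to handle a field that depends on time. The proof has three ingredients.

**Sections 2–4: the multiscale expansion.** We construct the effective potentials to all orders in a space-time dependent field. The flow is compared with the free flow in the presence of the same field. Instead of expanding in Gallavotti–Nicolò trees, we solve a fixed point problem in a Banach space, in the spirit of [GMR21].

**Section 5: imaginary time.** For fields within $O(1/L)$ of $h_c$, we show that the traces of all products of imaginary-time evolutions have the same limits as in the free chain. For fields further away, we bound the two- and four-point functions of the transverse magnetization.

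**Section 6: real time.** This is the main new step. We write an approximate solution of the limiting Schrödinger equation as a finite combination of imaginary-time evolutions of the ground state. The same combination makes sense in the interacting chain, and the norm of its error is again an imaginary-time quantity. This is a time-dependent relative of Trotter's approximation theorem [Tr58]. Outside the critical region, an adiabatic estimate with the correct dependence on $h-h_c$ completes the proof.

## 2 The nearest-neighbor model

### 2.1 Diagonalization

Let $\gamma_{1,x}=(\prod_{y<x}X_y)Z_x$ and $\gamma_{2,x}=(\prod_{y<x}X_y)Y_x$, extended by $\gamma_{a,x+L}=-\gamma_{a,x}$. In the sector $P=1$,
$$X_x=i\gamma_{1,x}\gamma_{2,x},\qquad Z_xZ_{x+1}=i\gamma_{2,x}\gamma_{1,x+1}.$$
These operators generate all local operators commuting with $P$. Hence, in that sector, each Hamiltonian below equals a translation invariant even polynomial in the Majorana operators $\gamma$. From now on we let this polynomial act on the whole space of dimension $2^L$, and take traces there. We may assume that $V_0$ has no constant term.

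Let $H_0(M)$ be (1.1) with $\lambda=0$ and $h=1+M$. By the exact solution (see [Dz05]), the Hilbert space is a tensor product of copies of $\mathbb C^4$ indexed by $k\in\mathcal K$, $k<\pi L$, and
$$\tfrac L2H_0(\mu/L)=\sum_k\mathfrak h^L_k(\mu),\qquad 
\mathfrak h^L_k(\mu)=\Big[\big(\mu+L-L\cos\tfrac kL\big)\sigma^3+L\sin\tfrac kL\,\sigma^1\Big]\oplus0 .$$
The basis does not depend on $\mu$. For real $M$ the ground state is simple. It has $P=1$, by continuity from $M=+\infty$.

### 2.2 The scaling limit

Let $\pi^L_k(\mu)$ be the Taylor polynomial of degree two, at $\mu=0$, of the positive eigenvalue of $\mathfrak h_k^L(\mu)$. Put
$$A_L^0(\mu)=\sum_k\big(\mathfrak h^L_k(\mu)+\pi^L_k(\mu)\big).$$

Extend $\mathfrak h_k$ by zero to $\mathbb C^4$. For real $\mu$, let $\Omega_k(\mu)$ be its real normalized ground state, chosen smoothly in $\mu$. Then $\|\partial_\mu\Omega_k\|\le1/(2k)$. Therefore all the vectors $\Omega(\mu)=\bigotimes_k\Omega_k(\mu)$ belong to a single infinite tensor product $\mathcal H$. On $\mathcal H$ define
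$$A(\mu)=\sum_k\big(\mathfrak h_k(\mu)+\omega_k(\mu)\big)+e(\mu),\qquad e(\mu)=\sum_k\Big(k+\frac{\mu^2}{2k}-\omega_k(\mu)\Big).$$
This operator has a basis of product eigenvectors, and its lowest eigenvalue $e(\mu)$ is simple, with gap at least $\pi$.

**Lemma 2.1.** *For each $n$, $\operatorname{Tr}\prod_{i=1}^ne^{-\theta_iA^0_L(\mu_i)}$ converges as $L\to\infty$, locally uniformly in $\theta_i\in(0,\infty)$ and $\mu_i\in\mathbb C$. For real $\mu_i$ the limit is $\operatorname{Tr}\prod_ie^{-\theta_iA(\mu_i)}$.*

*Proof.* The trace is a product over $k$, and each factor converges. It suffices to show that the factors are $1+O(k^{-2})$, uniformly in $L$.

The matrix $\mathfrak h_k^L(\mu)$ is a bounded perturbation of $\mathfrak h^L_k(0)$, whose nonzero eigenvalues have modulus at least $2k/\pi$. For large $k$, the perturbed lowest eigenvalue is $-\pi_k^L(\mu)+O(k^{-2})$. Its eigenprojection differs from the unperturbed one by an off-diagonal term of order $1/k$, plus $O(k^{-2})$. The trace of a product of $n$ such projections is thus $1+O(k^{-2})$. The other eigenvalues contribute $O(e^{-ck})$. ∎

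### 2.3 The propagator: multiscale decomposition and bounds

Points of $\mathbb X=\mathbb R\times\mathbb Z$ are written $z=(z_0,z_1)$, where $z_0$ is imaginary time, and $\int dz$ includes the sum over $z_1$. Let $\Lambda$ be the torus with periods $\beta$ and $L$, and put $\ell=\min(\beta,L)$. For a Fourier multiplier $\hat C$ on $\mathbb R\times[-\pi,\pi]$, we write $C$ for its kernel on $\mathbb X$ and $C^\Lambda$ for its antiperiodic kernel on $\Lambda$. When $C$ is integrable, $C^\Lambda$ is the signed sum of the translates of $C$ by the periods.

The time-ordered two-point function of the $\gamma$'s in the Gibbs state of $H_0(M)$ has multiplier $D_M^{-1}$, where
$$D_M(k)=\tfrac i2k_0+\sin k_1\,\sigma^1+(1+M-\cos k_1)\,\sigma^2 .$$
At equal times we take the mean of the two one-sided limits. We only need $M\in I:=[-3/2,2h_{\max}]$, where $\|D_M(k)^{-1}\|\le C(|k|+|M|)^{-1}$. We write $\hat g=D_0^{-1}$.

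Fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|k|\le1/2$ and to $0$ for $|k|\ge1$. Given $b\ge2$, put $r_j=b^j$ and $\chi_j(k)=\chi(r_jk)$ for $j\ge0$, and put $r_{-1}=1$. Define
$$\hat g_{\ge j}=\chi_j\hat g,\qquad g_j=g_{\ge j}-g_{\ge j+1}\quad(j\ge0),\qquad g_{-1}=g-g_{\ge0}.$$

Write $\xi=(a,z)$ with $a\in\{1,2\}$. A covariance $C$ has *Pfaffian constant* $\kappa$ if
$$\big|\operatorname{Pf}[t_{ii'}C(\xi_i,\xi_{i'})]_{i,i'\le n}\big|\le\kappa^n$$
for all even $n$, all $\xi_i$, and all real positive semidefinite $t$ with unit diagonal. By the expansion of the Pfaffian of a sum, these constants add when covariances are added.

We call $C$ *admissible at scale $r$* if $C$ and $C^\Lambda$ have Pfaffian constant $\kappa r^{-1/2}$ and
$$|C(z)|\le\mathsf a\,r^{-1}(1+|z|/r)^{-12}.$$

**Proposition 2.2.** *There is a constant $\kappa\ge1$, independent of $b$ and $\Lambda$, such that:*

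1. *For $j\ge-1$, $g_j$ is admissible at scale $r_j$, with $\mathsf a=\mathsf a(b)$. For $j\ge0$, $g^\Lambda_{\ge j}$ has Pfaffian constant $\kappa r_j^{-1/2}$.*

2. *If $r_j\le\ell$, then $|g_j^\Lambda(z)-g_j(z)|\le C_b\,r_j^{-1}(r_j/\ell)^4(1+|z|/r_j)^4$.*

3. *Let $\varepsilon>0$ and $M\in I$. If $|M|\ge\varepsilon$, then $D_M^{-1}$ is admissible at scale $1$. If $\varepsilon\le r_j|M|\le1$, then*
$$\hat C_{j,M}=\chi_j(1-\chi_j)D_0^{-1}+\chi_j^2D_M^{-1}$$
*is admissible at scale $r_j$. In both cases $\mathsf a=\mathsf a(\varepsilon,h_{\max})$.*

The proof is in Appendix A.

## 3 Grassmann representation of the generating function

We introduce a coupling $u$, counterterms $c=(c_1,c_2,c_3,c_4)$, and a small constant $\delta>0$, and set
$$\hat H(M)=-(1+c_2)\sum_xZ_xZ_{x+1}-\Big(1+c_1+\big(1+\tfrac{c_4}\delta\big)M\Big)\sum_xX_x+u\sum_xV_x .$$
Then $H(h)=\frac v2\hat H\big(\zeta(h-h_c)\big)$, provided
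$$\lambda=\frac u{1+c_2},\qquad h_c=\frac{1+c_1}{1+c_2},\qquad v=\frac2{1+c_2},\qquad\zeta=\frac{1+c_2}{1+c_4/\delta}. \tag{3.1}$$
We will choose $c=c(u)$ analytic, with $c(0)=0$. Inverting $u\mapsto\lambda$ then gives the functions of Theorem 1.1.

For a bounded function $J$ of time, define the generating function
$$\Xi[J]=\frac{\operatorname{Tr}\,\mathcal T\exp\big(-\int_0^\beta\hat H(\delta J(z_0))\,dz_0\big)}{\operatorname{Tr}e^{-\beta H_0(0)}} ,$$
where $\mathcal T$ denotes time ordering. Let $\psi_a(z)$ be antiperiodic Grassmann variables. Let $\mathbb E_C$ be the linear functional that sends a monomial to the Pfaffian of $C^\Lambda$ on its arguments. Write $V_x$ as a combination of products of distinct Majorana operators, and replace $\gamma$ by $\psi$ to obtain $V(z)$. The Dyson series and Wick's rule give $\Xi[J]=\mathbb E_g[e^{\mathcal U}]$, where
$$\mathcal U(\psi,J)=\int_\Lambda dz\,\Big[\big(c_1+(\delta+c_4)J(z)\big)\,i\psi_1(z)\psi_2(z)+c_2\,i\psi_2(z)\psi_1(z+\hat e_1)-uV(z)\Big].$$
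Identities of this kind are meant, for now, as identities of formal power series in $u,c,J$.

The counterterm $c_3$ does not appear in the Hamiltonian. It normalizes the field. Fix a smooth, real, even function $q$ supported in $(-1,1)$, with integral one. Let $\Theta$ be the multiplier $\exp(c_3\hat q(k_0))$, and set
$$\mathcal V(\psi,J)=\mathcal U(\Theta\psi,J)-\tfrac12\big(\psi,(\Theta^2-1)D_0\psi\big).$$

**Proposition 3.1.** *For $\beta\ge1$, we have $\Xi[J]=e^{-2c_3q(0)\beta L}\,\mathbb E_g[e^{\mathcal V}]$.*

*Proof.* The last term of $\mathcal V$ changes the covariance to $\Theta^{-2}g$, under which $\Theta\psi$ has covariance $g$. It also multiplies the expectation by $\exp(\frac12\operatorname{Tr}\log\Theta^2)$. By Poisson summation this factor is $e^{2c_3q(0)\beta L}$. ∎

The polynomial $\mathcal V$ and all the covariances $g_j$ are invariant under the two substitutions
$$(\psi_1,\psi_2)(z)\to(\psi_2,-\psi_1)(z_0,-z_1),\qquad(\psi_1,\psi_2)(z)\to(i\psi_1,-i\psi_2)(-z_0,z_1), \tag{3.2}$$
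with $J$ reflected accordingly. The first expresses reflection symmetry. The second expresses the invariance of a real Hermitian matrix under transposition, which fixes $\gamma_1$, changes the sign of $\gamma_2$, and reverses products. Moreover, complex conjugation combined with $\psi_2\to-\psi_2$ preserves the covariances and replaces $(u,c)$ by $(\bar u,\bar c)$.

## 4 The renormalized expansion

### 4.1 Effective potentials and kernels

A *potential* is a family $W=(W_{n,m})$, with $n\ge2$ even and $m\ge0$, of translation invariant complex measures on $(\{1,2\}\times\mathbb X)^n\times\mathbb X^m$. They are antisymmetric in the first $n$ arguments and symmetric in the last $m$, and $W$ is invariant under (3.2). To obtain a functional on $\Lambda$, integrate $W_{n,m}$ against $n$ fields $\psi$ and $m$ sources $J$, with one point restricted to a fundamental domain. Kernels with $n=0$ are called *vacuum kernels*; for $n=m=0$ the kernel is a number, multiplied by $\beta L$ in the functional. For both kinds of kernels we set
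$$\|W\|_{j,\rho}=\sum_{n,m}r_j^{\,2-n/2-m}\rho^n\int^*|W_{n,m}|\,\big(1+\operatorname{diam}/r_j\big)^p .$$
The star means that one point is held fixed, and $\operatorname{diam}$ is the diameter of the set of all points. We use $p=8$ for the flow in the plane and $p=4$ for the flow on $\Lambda$.

The logarithm of $\mathbb E_C[e^{W(\psi+\cdot)}]$ is a sum over $s\ge1$ of $1/s!$ times the truncated expectation of $s$ copies of $W$. We use the Battle–Brydges–Federbush–Kennedy formula ([BK87, AR98], recalled in [AGG22, Section 4]). For $s$ even monomials, one chooses the legs that remain external, and a spanning tree on the $s$ monomials whose lines join pairs of the other legs. Each choice contributes
$$\pm\prod_{\text{tree lines}}C^\Lambda\ \int dP(t)\,\operatorname{Pf}[t_{ii'}C^\Lambda]. \tag{4.1}$$
The Pfaffian runs over the remaining legs, and $i,i'$ label the monomials containing them. The probability measure $P$ depends on the tree and is supported on positive semidefinite matrices with unit diagonal.

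Write each $C^\Lambda$ on a tree line as a signed sum of translates of $C$. Then translate the branch beyond that line by the corresponding period. An odd number of the legs of the branch are external or enter the Pfaffian, so the two signs cancel. The result is the functional of a kernel on $\mathbb X$, given by (4.1) with $C$ on the tree lines and $C^\Lambda$ in the Pfaffian.

We call $\mathcal E^\Lambda W$ its part with $n\ge2$, and $\mathcal F^\Lambda W$ its vacuum part. The maps $\mathcal E,\mathcal F$ of the plane are obtained by putting $C$ in the Pfaffian as well. A subscript $j$ means that $C=g_j$. All these maps respect the symmetries of Section 3.

**Lemma 4.1.** *Let $C$ be admissible at scale $r_j$, and let $\rho'=\rho+4\kappa+2$. The term of order $s$ of each of these maps has norm $\|\cdot\|_{j,\rho}$ at most $(C\mathsf a)^{s-1}\|W\|^s_{j,\rho'}$.*

*If $C=g_j$ and $r_j\le\ell$, the terms on $\Lambda$ and in the plane differ by at most $C_b(r_j/\ell)^4(C\mathsf a)^{s-1}\|W\|_{j,\rho'}^s$. In this last bound the difference is measured with $p=4$, and $W$ with $p=8$.*

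*Proof.* The weight of the set of all points is at most the product of the weights of the monomials and of the tree lines. Integrating along the tree gives a factor $C\mathsf ar_j$ per line. Each leg in the Pfaffian gives $\kappa r_j^{-1/2}$. These powers of $r_j$ match those in the norms.

For $s\ge2$ there are $(s-2)!/\prod_i(d_i-1)!$ trees with degrees $d_i$. A monomial with $n_i$ legs can be attached to the tree in $d_i!\binom{n_i}{d_i}$ ways. The first claim follows from
$$\sum_dd\binom nd(\rho+\kappa)^{n-d}\le(\rho+\kappa+2)^n .$$
For $s=1$ there is no tree, and the factor is $(\rho+\kappa)^n$.

For the second claim, interpolate linearly between $g_j$ and $g_j^\Lambda$ in the Pfaffian, and differentiate. If it has $n'$ legs, we get at most $2^{n'}$ terms. Each is an entry of $g_j^\Lambda-g_j$ times a smaller Pfaffian with constant $2\kappa r_j^{-1/2}$. Proposition 2.2(2) bounds the entry, at the cost of four powers of the weight. Thus $\kappa$ is replaced by $4\kappa$. ∎

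From now on $\rho=8\kappa+4$ and $\|\cdot\|_j=\|\cdot\|_{j,\rho}$. Lemma 4.1 then bounds the output with radius $\rho/2$ by the input with radius $\rho$.

### 4.2 Localization and interpolation

Fix a real Schwartz function $\eta$ on $\mathbb R^2$, even in each variable, with $\hat\eta=1$ for $|k|\le1$ and $\hat\eta=0$ for $|k|\ge2$. Let $S_j$ convolve every $\psi$-leg of a potential with $\eta_j(z)=r_j^{-2}\eta(z/r_j)$. Since $\eta_j*g_{\ge j}=g_{\ge j}$, this does not change expectations with respect to $g_{\ge j}$. Define
$$W^{-1}=\mathcal V,\qquad W^{j+1}=R_jW^j:=S_{j+1}\mathcal E_jW^j,\qquad F^j=\mathcal F_jW^j,$$
and define $W^{j,\Lambda},F^{j,\Lambda}$ in the same way. The addition formula for Gaussian expectations gives, for $N\ge0$,
$$\Xi[J]=\exp\Big(-2c_3q(0)\beta L+\sum_{j=-1}^{N-1}F^{j,\Lambda}[J]\Big)\,\mathbb E_{g_{\ge N}}\big[e^{W^{N,\Lambda}}\big]. \tag{4.2}$$
The first step $R_{-1}$ involves no change of scale. There we apply Lemma 4.1 with a larger radius, which is harmless because $\mathcal V$ is a polynomial.

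For $\upsilon\in\mathbb C^4$ and $\varphi=\eta_j*\psi$, let
$$e^j(\upsilon)=\int dz\,\Big[\Big(\frac{\upsilon_1}{r_j}+\upsilon_4J\Big)i\varphi_1\varphi_2+\frac{\upsilon_2}4\big(\varphi_1\partial_0\varphi_1+\varphi_2\partial_0\varphi_2\big)+\upsilon_3\,i\varphi_2\partial_1\varphi_1\Big].$$

Consider the moments of $W_{2,0}$ and $W_{2,1}$, with one point fixed. Their zeroth moments are antisymmetric $2\times2$ matrices. The two first moments of $W_{2,0}$ are symmetric matrices. By (3.2), the one in the time direction is a multiple of the identity, and the one in the space direction is off-diagonal.

Hence there is a unique $\upsilon=\upsilon^j(W)$ for which all these moments vanish in $W-e^j(\upsilon)$. We put $\mathcal L_jW=e^j(\upsilon)$ and $\mathcal R_j=1-\mathcal L_j$. Both $|\upsilon|$ and $\|\mathcal L_jW\|_j$ are at most $C\|W\|_{j,\rho/2}$, with $C$ independent of $b$. Smoothing preserves the moments, and
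$$S_{j+1}e^j(\upsilon)=e^{j+1}(\mathsf B\upsilon),\qquad\mathsf B=\operatorname{diag}(b,1,1,1). \tag{4.3}$$

**Lemma 4.2.** *There is $C$, independent of $b$, such that for large $b$ and $j\ge0$,*
$$\|S_{j+1}W\|_{j+1}\le Cb\,\|W\|_{j,\rho/2},\qquad\|S_{j+1}\mathcal R_jW\|_{j+1}\le Cb^{-1}\|W\|_{j,\rho/2}.$$

*Proof.* Smoothing and the change of norm multiply the $(n,m)$ term by at most $C^nb^{2-n/2-m}$. For large $b$ this is $O(b^{-1})$, uniformly in $(n,m)$, except for $(n,m)=(2,0),(2,1),(4,0)$. This proves the first bound.

In the three exceptional cases, the moments of $\mathcal R_jW$ of order less than $\nu$ vanish, where $\nu=2,1,1$ respectively. For $(4,0)$ the reason is the exclusion principle, as in [AGG22]: the zeroth moment is antisymmetric in four indices taking two values.

Fix one point at the origin, and let $d$ be the diameter. Regard $\prod_i\eta_{j+1}(z_i'-z_i)$ as a function of the $z_i$, with values in the weighted $L^1$ space of the variables $z_i'$. We may subtract its Taylor polynomial of degree $\nu-1$ at the origin. The remainder has norm at most $C(d/r_{j+1})^\nu$ if $d\le r_{j+1}$, and at most $C(d/r_{j+1})^p$ otherwise. Both are at most $Cb^{-\nu}(1+d/r_j)^p$. Finally, $2-n/2-m-\nu=-1$ in all three cases. ∎

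### 4.3 Choice of the counterterms

The derivative $R_j'$ of $R_j$ at zero is the Gaussian convolution followed by $S_{j+1}$. The convolution acts as the identity on kernels with $n=2$. By Lemmas 4.1–4.2 and (4.3), we can fix $b$ so large that, for $j\ge0$,
$$\|\mathcal R_{j+1}R_j'W\|_{j+1}\le\tfrac12b^{-1/2}\|\mathcal R_jW\|_j . \tag{4.4}$$
We also take $b$ so large that $R_j$ and $R_j^\Lambda$ have Lipschitz constant at most $b^2$ on a small ball. They are analytic on this ball, whose radius is independent of $j$ and $\Lambda$. Constants may depend on $b$ from now on.

**Proposition 4.3.** *For sufficiently small $\delta$ there are $u_0>0$ and an analytic function $c(u)$ on $|u|\le u_0$, real for real $u$ and with $c(0)=0$, such that for all $j\ge0$*
$$\|W^j(0)\|_j\le C\delta,\qquad\|W^j(u)-W^j(0)\|_j\le C|u|\,r_j^{-1/2}.$$

*Proof.* At $u=c=0$, all kernels have $n=2$ and $m\ge1$. The nonlinear terms of $R_j$ produce only kernels with $m\ge2$, which have no local part. Thus $\upsilon^j(W^j)=(0,0,0,\delta)$ for every $j$. By (4.4), the norms $y_j=\|\mathcal R_jW^j\|_j$ satisfy $y_{j+1}\le\frac12y_j+C(\delta+y_j)^2$. This proves the first bound.

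Put $\Delta^j=W^j(u)-W^j(0)$, and consider the equations
$$\Delta^0=R_{-1}\mathcal V(u,c)-W^0(0),\qquad\Delta^{j+1}=R_j\big(W^j(0)+\Delta^j\big)-R_j\big(W^j(0)\big).$$
The unknowns are $c$ and the sequence $\Delta$, with norm $\sup_jr_j^{1/2}\|\Delta^j\|_j$. The equations are analytic and are solved by zero at $u=0$. Their linearization there differs by $O(\delta)$ from the linearization at $\delta=0$. By the implicit function theorem, it suffices to show that the latter is invertible.

We must therefore solve
$$\Delta^0=Tc+G^0,\qquad\Delta^{j+1}=R_j'\Delta^j+G^{j+1}$$
for a given sequence $G$ of finite norm. Here $Tc$, the derivative in $c$ of the first step, has only kernels with $n=2$. Reading off the moments from $\mathcal V$ gives
$$\upsilon^0(Tc)=(c_1-c_2,\ -2c_3,\ c_2+2c_3,\ c_4),$$
which is an invertible function of $c$.

By (4.4), $\|\mathcal R_j\Delta^j\|_j\le Cr_j^{-1/2}(|c|+\|G\|)$. The local parts $\upsilon_j=\upsilon^j(\Delta^j)$ satisfy
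$$\upsilon_{j+1}=\mathsf B\upsilon_j+\mathfrak b_j,\qquad|\mathfrak b_j|\le Cr_j^{-1/2}\|G\| .$$
The vector $\mathfrak b_j$ does not depend on $c$, because on kernels with $n=2$ the map $R_j'$ is just $S_{j+1}$.

Since $\|\mathsf B^{-1}\|\le1$, we have $\upsilon_j\to0$ if and only if $\upsilon_0=-\sum_{i\ge0}\mathsf B^{-i-1}\mathfrak b_i$. This determines $c$. It also gives
$$\upsilon_j=-\sum_{i\ge j}\mathsf B^{j-i-1}\mathfrak b_i=O(r_j^{-1/2}\|G\|),$$
which proves invertibility. The reality of $c(u)$ follows from uniqueness and the conjugation symmetry. ∎

We now fix $\delta$ and the function $c(u)$, and reduce $u_0$ whenever necessary. Constants may depend on $\delta$.

### 4.4 The flow in finite volume

Write $\Delta F^j=F^j(u)-F^j(0)$, and similarly on $\Lambda$.

**Proposition 4.4.** *For $r_j\le\ell$, we have $W^{j,\Lambda}(0)=W^j(0)$ and*
$$\|W^{j,\Lambda}(u)-W^j(u)\|_j+\|\Delta F^{j,\Lambda}-\Delta F^j\|_j\le C|u|\,(r_j/\ell)^4\,r_j^{-1/2}. \tag{4.5}$$
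*Also $\|F^{j,\Lambda}\|_j\le C$, and $\|\Delta F^j\|_j\le C|u|r_j^{-1/2}$ for all $j$. The identity (4.2) holds for $|u|\le u_0$, $r_N\le\ell$ and $r_N\|J\|_\infty\le1$.*

*Proof.* At $u=0$ all monomials are quadratic. A term of (4.1) with external legs then has an empty Pfaffian, so $R_j^\Lambda W^j(0)=R_jW^j(0)$.

By Lemma 4.1, the analytic maps $R_j^\Lambda-R_j$ and $\mathcal F_j^\Lambda-\mathcal F_j$ are $O((r_j/\ell)^4)$ on a small ball. By Cauchy's estimate, so are their Lipschitz constants on a smaller ball. Hence $d_j=\|W^{j,\Lambda}(u)-W^j(u)\|_j$ obeys
$$d_0\le C|u|\ell^{-4},\qquad d_{j+1}\le b^2d_j+C|u|(r_j/\ell)^4r_j^{-1/2}.$$
Since $4-\frac12>2$, induction gives the first half of (4.5) and keeps the flow in the ball. The bounds on the vacuum kernels follow from the same Lipschitz estimates.

Finally, by Proposition 2.2(1), any potentials $W_1,\dots,W_s$ satisfy
$$\big|\mathbb E_{g_{\ge N}}[W_1\cdots W_s]\big|\le\prod_i\big(\beta Lr_N^{-2}\|W_i\|_N\big). \tag{4.6}$$
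Thus both sides of (4.2) are analytic in $u$ and in the amplitude of $J$, and they have the same Taylor series. ∎

## 5 Estimates in imaginary time

### 5.1 The critical window

**Proposition 5.1.** *Let $u$ be real. There are real quadratic polynomials $p_L$ such that the operators $A_L(\mu)=\frac L2\hat H(\mu/L)+p_L(\mu)$ satisfy*
$$\operatorname{Tr}\prod_{i=1}^ne^{-\theta_iA_L(\mu_i)}-\operatorname{Tr}\prod_{i=1}^ne^{-\theta_iA^0_L(\mu_i)}=O(L^{-1/2})$$
*for every $n$, locally uniformly in $\theta_i\in(0,\infty)$ and $\mu_i\in\mathbb C$.*

*Proof.* Take $\beta=\frac L2\sum_i\theta_i$, and let $J=\mu_i/(\delta L)$ on successive time intervals of lengths $\theta_iL/2$. Choose $N$ with $r_N\le\ell$, $r_N\|J\|_\infty\le1/2$, and $r_N$ comparable to $L$. Let $\mathcal I(u)$ be the last factor in (4.2). By (4.6) and Propositions 4.3–4.4,
$$\mathcal I(0)=O(1),\qquad\mathcal I(u)-\mathcal I(0)=O(L^{-1/2}). \tag{5.1}$$

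Let $f_m^j$ be the integral of $\Delta F^j_{0,m}$ with one point fixed. It is real, and $|f_m^j|\le Cr_j^{m-5/2}$. For $m\le2$ we may therefore define $f_m=\sum_{j\ge-1}f_m^j$. Put $f(J)=f_0+f_1J+f_2J^2$. We claim that
$$\sum_{j<N}\Delta F^{j,\Lambda}[J]=L\int_0^\beta f(J(z_0))\,dz_0+O(L^{-1/2}). \tag{5.2}$$
Recall that $\beta L=O(L^2)$ and $J=O(1/L)$. There are four errors.

- The terms with $m\ge3$ contribute at most $C\sum_{j<N}r_j^{1/2}/L$.
- For $m\le2$, replacing $\Delta F^{j,\Lambda}$ by $\Delta F^j$ costs at most $C\sum_{j<N}(r_j/L)^{2+m}r_j^{-1/2}$, by (4.5).
- For $m=2$, we replace $J(z)J(z')$ by $J(z)^2$. Since $J$ has at most $n$ jumps, $\int_\Lambda|J(z+y)-J(z)|\,dz\le C|y|$. The cost is at most $C\sum_{j<N}r_j^{1/2}/L$.
- Adding the scales $j\ge N$ to $f_m$ costs at most $CL^{2-m}r_N^{m-5/2}$.

Each is $O(L^{-1/2})$, which proves (5.2). Now define
$$p_L(\mu)=\sum_k\pi_k^L(\mu)+\frac{L^2}2\Big(f\Big(\frac\mu{\delta L}\Big)-2c_3q(0)\Big).$$
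By (4.2) and (5.2), the two traces in the statement are $e^{\mathcal G+O(L^{-1/2})}\mathcal I(u)$ and $e^{\mathcal G}\mathcal I(0)$, where
$$\mathcal G=\log\operatorname{Tr}e^{-\beta H_0(0)}-\sum_{i,k}\theta_i\pi^L_k(\mu_i)+\sum_{j<N}F^{j,\Lambda}(0)[J].$$

By (5.1), it remains to show that $\mathcal G=O(1)$. Replace all $\mu_i$ by $w\mu_i$, and expand in $w$. The terms of degree at least three add up to at most $C\sum_{j<N}r_j/L=O(1)$. For the terms of degree at most two, note that $e^{\mathcal G}$ is the quotient of the free trace by $\mathcal I(0)$. Both are bounded analytic functions on $|w|\le1$, by Lemma 2.1 and (5.1), and both are at least $1$ at $w=0$. The first three Taylor coefficients of their logarithms are therefore bounded. ∎

### 5.2 Outside the window

Let $\mathcal C_n(t_1,\dots,t_{n-1})$ be the connected correlation, in the ground state of $\hat H(M)$, of $n$ copies of $\sum_xX_x$ separated by imaginary times $t_i\ge0$.

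**Proposition 5.2.** *Let $u$ be real, $L$ large, $M\in I$ and $|M|\ge1/L$. Then the ground state of $\hat H(M)$ is simple and has $P=1$. For $n\in\{2,4\}$ and $a\in\{1,2,3\}$,*
$$\int_{t_i\ge0}|\mathcal C_n|\,\Big(\sum_it_i\Big)^a\,dt\le CL\,|M|^{2-n-a}. \tag{5.3}$$

*Proof.* Take $\beta\ge L$ and $J=M/\delta+J'$. For the moment, let $u$ be complex.

Suppose first that $|M|\le\delta/2$. Let $N$ be the largest integer with $r_N|M|\le\delta/2$, so that $r_N\le L$. The expectation in (4.2) involves only the finitely many Fourier modes in the support of $\chi_N$. On these modes all the smoothing operators act trivially. With $\mathsf m=D_M-D_0$ and $\hat g_<=(1-\chi_N)\hat g$, the free potential at $J'=0$ is therefore
$$W^N(0)[M/\delta]=-\tfrac12\big(\psi,\mathsf m(1+\hat g_<\mathsf m)^{-1}\psi\big).$$
Absorb this term into the Gaussian expectation. The normalizing factor is nonzero, because $D_M$ is invertible. The new covariance is
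$$(1+\hat g_<\mathsf m)(1+\hat g\mathsf m)^{-1}\chi_N\hat g=\chi_N\hat g-\chi_N^2\big(\hat g-D_M^{-1}\big)=\hat C_{N,M}.$$
It is admissible at scale $r_N$, by Proposition 2.2(3).

The remaining potential is $W^{N,\Lambda}(u)[M/\delta+J']-W^N(0)[M/\delta]$. Regard it as a potential with source $J'/\delta'$, for a small constant $\delta'$. Its norm is $O(|u|+\delta')$. Once $\delta'$ and $u_0$ are small, Lemma 4.1 applies, and the last expectation is the exponential of a vacuum functional of bounded norm.

If $|M|>\delta/2$, we instead expand directly around $H_0(M)$. The covariance $D_M^{-1}$ is admissible at scale $1$, and the potential again has norm $O(|u|+\delta')$. One application of Lemma 4.1 suffices.

In both cases we obtain two conclusions. First, $\operatorname{Tr}e^{-\beta\hat H(M)}\ne0$ for all $|u|\le u_0$ and $\beta\ge L$. By Lemma B.1, the multiplicity of the lowest eigenvalue does not depend on real $u$. It is one at $u=0$, and the ground state has $P=1$ by continuity.

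Second, the term of degree $n$ in $J'$ of $\log\Xi$ comes from a sum of vacuum kernels with scales $r_j\le C/|M|$. The integral of such a kernel against $\operatorname{diam}^a$ is at most $Cr_j^{n-2+a}$. The connected correlations at inverse temperature $\beta$ are, up to a constant factor, the periodizations of these kernels. If $\sum t_i\le\beta/2$, every lift to $\mathbb X$ has diameter at least $\sum t_i$. Summing over $j$ and over the position of the first point gives (5.3), restricted to $\sum t_i\le\beta/2$, for the thermal correlations. Let $\beta\to\infty$ and apply Fatou's lemma. ∎

## 6 Real-time dynamics

### 6.1 Evolution in the critical window

**Proposition 6.1.** *Let $\mu_L\to\mu$ in $C^1([s_0,s_1];\mathbb R)$. Let $\psi_L$ solve $i\partial_s\psi_L=A_L(\mu_L(s))\psi_L$, starting from the ground state at $s_0$. Let $\bar p_k$ be the probability of the upper level at $s_1$ for the evolution generated by $\mathfrak h_k(\mu(s))$, started in the lower level at $s_0$.*

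*Then, at time $s_1$, the distribution of $A_L-\min\operatorname{spec}A_L$ converges weakly to that of $\sum_k2\omega_k(\mu(s_1))B_k$, with independent $B_k$ of means $\bar p_k$. The probability of the ground state converges to $\prod_k(1-\bar p_k)$.*

*Proof.* Write $G_L(\theta,\mu)=e^{-\theta A_L(\mu)}$ and $G(\theta,\mu)=e^{-\theta A(\mu)}$. A *word* is a finite, possibly empty, product of such operators with real parameters. A linear combination $Q$ of words in $G$ has an obvious counterpart $Q_L$ in $G_L$. Let $\Omega_L$ and $\Omega$ be the ground states at time $s_0$.

*Step 1: convergence of inner products.* By Lemma 2.1 and Proposition 5.1, $\operatorname{Tr}G_L(\theta,\mu)\to\operatorname{Tr}G(\theta,\mu)$. The continuity theorem for Laplace transforms shows that the eigenvalues of $A_L(\mu)$ converge with multiplicities, locally uniformly in $\mu$. In particular, for large $L$ the ground state is simple and the gap is at least $\pi-o(1)$.

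If $E_L$ is the lowest eigenvalue at time $s_0$, it follows that
$$\lim_{\theta\to\infty}\ \limsup_{L\to\infty}\ \big\|e^{\theta E_L}G_L(\theta,\mu_L(s_0))-|\Omega_L\rangle\langle\Omega_L|\big\|_1=0 .$$
Convergence of traces of words therefore implies
$$\langle Q_L\Omega_L,Q'_L\Omega_L\rangle\longrightarrow\langle Q\Omega,Q'\Omega\rangle, \tag{6.1}$$
locally uniformly in the parameters of the words.

For complex $\mu$, the squared Hilbert–Schmidt norm of $G_L(1,\mu)$ is $\operatorname{Tr}G_L(1,\bar\mu)G_L(1,\mu)$, which is locally bounded uniformly in $L$. By Cauchy's estimate, so is $\partial_\mu^2G_L(1,\mu)$. The Hilbert–Schmidt norms of second differences converge, so $G(1,\mu)$ has a locally Lipschitz derivative in $\mu$. Also, $\partial_\theta^2G_L$ is uniformly bounded near $\theta=1$, since $A_L$ is uniformly bounded below.

Consequently $\partial_\mu G_L(1,\mu)$ and $A_L(\mu)G_L(1,\mu)$ are approximated in norm by difference quotients, uniformly in $L$, and the same holds for $G$. Thus (6.1) remains true for words containing these two kinds of factors.

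*Step 2: an approximate solution in the limit.* Let $\psi_k(s)$ solve $i\partial_s\psi_k=(\mathfrak h_k+\omega_k)\psi_k$, starting from $\Omega_k(\mu(s_0))$. For a cutoff $K$, put
$$\Phi(s)=e^{-i\int_{s_0}^se(\mu)}\ \bigotimes_{k\le K}\psi_k(s)\otimes\bigotimes_{k>K}\Omega_k(\mu(s)).$$
Since $\partial_\mu\Omega_k\perp\Omega_k$,
$$\big\|\big(i\partial_s-A(\mu(s))\big)\Phi\big\|=|\dot\mu|\,\Big(\sum_{k>K}\|\partial_\mu\Omega_k\|^2\Big)^{1/2}\le CK^{-1/2}.$$
Given $\varepsilon>0$, choose $K$ so that the time integral of this residual is at most $\varepsilon$. The vector $\Phi(s)$ is a finite combination of eigenvectors of $A(\mu(s))$. Hence $\Phi(s)=G(1,\mu(s))\,\Upsilon(s)$, where $\Upsilon$ is a $C^1$ curve in $\mathcal H$.

Let $\Pi$ be the projection onto the closure of the set of vectors $Q\Omega$. It commutes with every $G(\theta,\mu)$. Both $\Pi\Phi$ and $(1-\Pi)\Phi$ therefore have integrated residual at most $\varepsilon$. The second curve starts from zero, so its norm stays below $\varepsilon$.

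Approximate $\Pi\Upsilon$ in $C^1$ by a finite sum $\sum_ia_i(s)Q^{(i)}\Omega$, with scalar $C^1$ coefficients. The operators $G$, $AG$ and $\partial_\mu G$ at $\theta=1$ are bounded. We can thus arrange that
$$\tilde\Phi(s)=G(1,\mu(s))\sum_ia_i(s)Q^{(i)}\Omega$$
has integrated residual at most $2\varepsilon$, and satisfies $\sup_s\|\tilde\Phi(s)-\Phi(s)\|\le2\varepsilon$.

*Step 3: transfer to the interacting chain.* Define
$$\tilde\Phi_L(s)=G_L(1,\mu_L(s))\sum_ia_i(s)Q^{(i)}_L\Omega_L .$$
The squared norm of $(i\partial_s-A_L(\mu_L(s)))\tilde\Phi_L$ is a finite combination of the inner products treated in Step 1. It converges, uniformly in $s$, to the squared norm of the residual of $\tilde\Phi$. Likewise $\|\tilde\Phi_L(s_0)-\Omega_L\|\to\|\tilde\Phi(s_0)-\Omega\|\le2\varepsilon$. The exact evolution is unitary, so Duhamel's formula gives
$$\limsup_{L\to\infty}\|\psi_L(s_1)-\tilde\Phi_L(s_1)\|\le4\varepsilon .$$

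Apply (6.1) once more, with a factor $G_L(\theta,\mu_L(s_1))$. Up to $O(\varepsilon)+o(1)$, the Laplace transform of the excitation energy in $\psi_L(s_1)$ equals that in $\Phi(s_1)$. The latter is the Laplace transform of $\sum_{k\le K}2\omega_kB_k$.

Duhamel's formula also gives $\bar p_k\le Ck^{-2}$, so the full sum is almost surely finite. Letting $K\to\infty$ and $\varepsilon\to0$ proves weak convergence. The ground state probability converges because the gap stays open. ∎

### 6.2 Evolution outside the window

We use the following standard form of the adiabatic estimate, which goes back to [Ka50].

**Lemma 6.2.** *Let $\mathsf H(M)$ be a smooth family of real symmetric matrices with simple lowest eigenvalue $\mathsf E(M)$ and real normalized eigenvector $\Omega(M)$. Let $R$ be the inverse of $\mathsf H-\mathsf E$ on $\Omega^\perp$, extended by zero, and let $\phi=R\,\partial_M\Omega$. If $M$ moves from $M'$ to $M''$ at constant speed $\dot M$, the evolution takes $\Omega(M')$ to $\Omega(M'')$, up to a phase, with an error at most*
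$$|\dot M|\,\Big(\|\phi(M')\|+\|\phi(M'')\|+\int_{[M',M'']}\|\partial_M\phi\|\,dM\Big).$$

*Proof.* We have $(i\partial_t-\mathsf H+\mathsf E)(\Omega+i\dot M\phi)=-\dot M^2\partial_M\phi$. Apply Duhamel's formula. ∎

**Proposition 6.3.** *For $\mathsf H=\hat H$, $M\in I$ and $|M|\ge1/L$,*
$$\|\phi\|\le CL/|M|,\qquad\|\partial_M\phi\|\le CL/M^2 .$$

*Proof.* Put $B=\partial_M(\mathsf H-\mathsf E)$. This is a multiple of $\sum_xX_x$ minus its ground state mean; we absorb the bounded multiple into the $\mathcal C_n$. With $P_0=|\Omega\rangle\langle\Omega|$, perturbation theory gives
$$\partial_M\Omega=-RB\Omega,\qquad\partial_MR=-RBR+R^2BP_0+P_0BR^2 .$$
Hence $\phi=-R^2B\Omega$, and
$$\partial_M\phi=RBR^2B\Omega+2R^2BRB\Omega-\langle\Omega,BR^3B\Omega\rangle\,\Omega . \tag{6.2}$$

Write $\mathcal C_2(t)=\int e^{-\omega t}d\nu(\omega)$, where $\nu$ is the spectral measure of $B\Omega$. By (5.3),
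$$\int\omega^{-a-1}d\nu\le CL|M|^{-a},\qquad a=1,2,3. \tag{6.3}$$
Thus $\|\phi\|^2\le CL|M|^{-3}\le CL^2M^{-2}$, and the last term of (6.2) is $O(L/M^2)$.

For the other two terms, write the powers of $R$ as integrals over imaginary time. The squared norms of $RBR^2B\Omega$ and $R^2BRB\Omega$ are the integrals over $t_1,t_2,t_3\ge0$ of
$$\mathcal C_4(t_1,t_2,t_3)+\mathcal C_2(t_1+t_2)\,\mathcal C_2(t_2+t_3)+\mathcal C_2(t_1+t_2+t_3)\,\mathcal C_2(t_2)$$
against $t_1t_2t_3$ and $t_2^3/6$, respectively. The pairing $\mathcal C_2(t_1)\mathcal C_2(t_3)$ is absent because the middle resolvent annihilates $\Omega$.

By (5.3), the term $\mathcal C_4$ contributes at most $CL|M|^{-5}\le CL^2M^{-4}$. The products give integrals against $d\nu(\omega)\,d\nu(\omega')$ of constant multiples of
$$\frac1{\omega^2\omega'^2(\omega+\omega')^2},\qquad\frac1{\omega\omega'(\omega+\omega')^4},\qquad\frac1{\omega^4(\omega+\omega')^2},\qquad\frac1{\omega^2(\omega+\omega')^4}.$$
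Each is at most $\omega^{-3}\omega'^{-3}$ or $\omega^{-4}\omega'^{-2}$. By (6.3), each integral is $O(L^2M^{-4})$. ∎

### 6.3 Proof of Theorem 1.1 and Corollary 1.2

Define $h_c,v,\zeta$ by (3.1). For small $\lambda$, the parameter $M=\zeta(h-h_c)$ stays in $I$ along the sweep. For $|M|\ge1/L$, the ground state of $\hat H(M)$ is simple and has $P=1$, by Proposition 5.2. For $|M|\le1/L$ and large $L$, it is simple by Step 1 of Proposition 6.1, and has $P=1$ by continuity. It is therefore the ground state of the spin chain in our sector.

Put $s=vt/L$ and $\alpha_L=\zeta L^2/(v\tau)$. Up to a phase, (1.2) becomes
$$i\partial_s\Psi=A_L(-\alpha_Ls)\Psi ,$$
and $\frac Lv(H-E)=A_L-\min\operatorname{spec}A_L$.

Fix a large number $a$. For $|s|\ge a$ we have $|M|\ge\alpha_La/L$, and the speed of $M$ in the time scale of $\hat H$ is $2\alpha_L/L^2$. By Lemma 6.2 and Proposition 6.3, the evolution from $h_i$ to $s=-a$ takes the ground state to the ground state, up to a phase and an error $C/a$. The same is true from $s=a$ to $h_f$. The constant is independent of $L$.

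Next apply Lemma 6.2 to $\mathfrak h_k(-\alpha s)$, for which $\|\phi\|\le Ck\omega_k^{-3}$ and $\|\partial_\mu\phi\|\le Ck\omega_k^{-4}$. Let $p_k^{(a)}(s)$ be the excitation probability for a start in the lower level at time $-a$. The lemma gives
$$p_k^{(a)}(s)\le C\alpha^2k^{-4},\qquad\lim_{a\to\infty}p_k^{(a)}(s)=p_k(s), \tag{6.4}$$
where the bound is uniform in $a$ and $s$, and the limit is uniform in $s$ for each $k$.

Apply Proposition 6.1 on $[-a,s]$. As $L\to\infty$, the energy distribution at time $s$ agrees with (1.3), with $p_k^{(a)}$ in place of $p_k$, up to an error $O(1/a)$ on bounded continuous test functions. Letting $a\to\infty$ and using (6.4) proves part 1.

By unitarity, the ground state probabilities at $h_f$ and at $s=a$ differ by $O(1/a)$. The latter converges to $\prod_k(1-p_k^{(a)}(a))$, up to $O(1/a)$. By (6.4) and the Landau–Zener formula, this product tends to (1.4). This proves part 2.

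For the corollary, part 1 shows that $\mathcal N$ converges in distribution to $\sum_k2\omega_k(\alpha s)B_k/(\alpha s)$. For each $k$, $\omega_k(\alpha s)/(\alpha s)\to1$ as $s\to\infty$. By (6.4), the mean of the terms with $k>K$ is $O(K^{-2})$, uniformly for $s\ge1$. This gives the limit $2\sum_kB_k$. Its mean satisfies
$$2\sum_{k\in\mathcal K}e^{-\pi k^2/\alpha}\sim\frac{\sqrt\alpha}{2\pi}\qquad(\alpha\to\infty),$$
and its variance is at most twice its mean. Chebyshev's inequality completes the proof. ∎

## Appendix A. Proof of Proposition 2.2

*Pfaffian bounds for cutoff covariances.* Suppose $\hat C$ is supported in $|k|\le1/r$ and $\|\hat C(k)\|\le C/|k|$. The Fourier representation writes the entries of the covariance as inner products of vectors whose squared norms are at most a constant times $\int\|\hat C\|\,dk\le C/r$.

The same bound holds on $\Lambda$. Indeed, every point $k'$ of the lattice cell centered at an antiperiodic momentum $k$ satisfies $|k'|\le2|k|$, so the Riemann sum is bounded by a constant times the integral of $1/|k'|$ over $|k'|\le2/r$.

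Multiplying the entries by $t_{ii'}$ amounts to taking tensor products with unit vectors. The Gram–Hadamard inequality and $\operatorname{Pf}^2=\det$ then give the Pfaffian constant $Cr^{-1/2}$. This covers $g_{\ge j}$, $g_j$ and $C_{j,M}$ for $j\ge0$, with a constant independent of $b$ and $\varepsilon$.

*Pfaffian bound for the full propagator.* We use Hölder's inequality, as in [BP17]. Write $t_{ii'}=w_i\cdot w_{i'}$ with real unit vectors $w_i$. Take independent fermionic copies $\gamma^{(\nu)}$ of the chain with Hamiltonian $H_0(M)$. The operators $\sum_\nu w_{i,\nu}\gamma^{(\nu)}_{a,x}$ are unitary.

By Wick's rule, the Pfaffian is a time-ordered Gibbs expectation of such operators, averaged with signs over the orderings of equal times. Hölder's inequality for Schatten norms bounds it by one. Subtracting $g_{\ge0}$ gives the bound for $g_{-1}$. The bounds in the plane follow by letting $\beta,L\to\infty$.

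*Decay.* For $j\ge0$, the multipliers $\hat g_j$ and $\hat C_{j,M}$ are smooth and supported in $|k|\le1/r_j$. Their derivatives of order $a$ are $O(r_j^{1+a})$. Integration by parts gives the stated decay.

The multipliers $\hat g_{-1}$ and $D_M^{-1}$, for $|M|\ge\varepsilon$, are smooth and periodic in $k_1$. All their derivatives of positive order are $O((1+k_0^2)^{-1})$. Their kernels are bounded, and remain bounded after multiplication by any monomial in $z$.

Finally, for $|z|\le\ell/2$, item 2 follows by summing the decay bound over the nonzero periods. For $|z|>\ell/2$ it follows from $|g_j|+|g_j^\Lambda|\le C/r_j$. ∎

## Appendix B. Absence of level crossings

The following is a form of the Beraha–Kahane–Weiss argument on the accumulation of zeros [BKW78].

**Lemma B.1.** *Let $\mathsf H(u)$ be an analytic family of matrices on a disc centered at zero, Hermitian for real $u$. Suppose $\operatorname{Tr}e^{-\beta\mathsf H(u)}$ has no zeros in the disc for all large $\beta$. Then the multiplicity of the lowest eigenvalue is the same for all real $u$ in the disc.*

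*Proof.* By Rellich's theorem, the eigenvalues near a real point $u_*$ are given by analytic functions $E_i(u)$. The functions $-\beta^{-1}\log|\operatorname{Tr}e^{-\beta\mathsf H(u)}|$ are harmonic and locally bounded below, uniformly in $\beta$. They converge to $\mathsf e(u)=\min_i\operatorname{Re}E_i(u)$ on the dense open set where distinct branches have distinct real parts. By Harnack's theorem and continuity, $\mathsf e$ is harmonic.

If $E_i(u_*)$ is the lowest eigenvalue, then $\operatorname{Re}E_i-\mathsf e$ is a nonnegative harmonic function vanishing at $u_*$, so it vanishes identically. All such branches therefore coincide, and the multiplicity is locally constant. ∎
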